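# Codimension 2 cycles on hyperkähler varieties of $K3^{[n]}$ type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $n\ge5$, the integral Hodge conjecture fails in codimension 2 on very general hyperkähler varieties of $K3^{[n]}$ type with a polarization of divisibility 1. The nonalgebraic class is an explicit combination of $c_2$ and the Beauville–Bogomolov class. We also decide the conjecture in codimension 2 for moduli spaces of sheaves of dimension at least 6 on K3 surfaces without real or complex multiplication.

## 1. Introduction

Let $X$ be a smooth projective complex variety. Let $Z^4(X)$ be the quotient of the group of Hodge classes in $H^4(X,\mathbb Z)$ by the subgroup of classes of algebraic cycles. The integral Hodge conjecture in codimension 2 is the vanishing of this group. It is a birational invariant, and Colliot-Thélène and Voisin [CTV, Théorème 3.7] showed that its 2-torsion subgroup is a quotient of the unramified cohomology group $H^3_{\rm nr}(X,\mathbb Z/2)$.

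The group $Z^4(X)$ may be nonzero [AH], even in Kodaira dimension zero [BO]. Among the building blocks of varieties with trivial canonical bundle, the integral Hodge conjecture holds for Calabi–Yau threefolds by Voisin [Vo], and fails for abelian varieties by Engel, de Gaay Fortman, and Schreieder [EGS]. We consider the hyperkähler case.

**Question 1.1.** Does $Z^4(X)$ vanish when $X$ is a projective hyperkähler manifold, for instance a moduli space of sheaves on a K3 surface?

For curve classes on varieties of $K3^{[n]}$ or generalized Kummer type, Mongardi and Ottem [MO] proved the integral Hodge conjecture. In degree 4, Novario [No] described the integral Hodge classes on Hilbert squares of general K3 surfaces. Varieties of $K3^{[n]}$ type have torsion-free cohomology [M1], so the obstructions of Atiyah and Hirzebruch vanish on them.

We answer Question 1.1 in the negative. Let $X$ be of $K3^{[n]}$ type, let $q^\vee\in H^4(X,\mathbb Q)$ be the class of the dual of the Beauville–Bogomolov form $q$, and set
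$$\eta_X:=(n-1)\,q^\vee-\tfrac12c_2(X).$$
The divisibility of a primitive class $h\in H^2(X,\mathbb Z)$ is the positive generator of $q(h,H^2(X,\mathbb Z))$. It divides $2n-2$.

**Theorem 1.2** (Theorem 3.5). *Let $(X,h)$ be a very general primitively polarized hyperkähler variety of $K3^{[n]}$ type, with $n\ge5$. Assume that $(2n-2)/\operatorname{div}(h)$ is divisible by 4. Then $\eta_X$ is an integral Hodge class which is not algebraic, and $2\eta_X$ is algebraic.*

Polarizations of divisibility 1 exist in every positive even degree.

**Corollary 1.3.** *Let $n\ge5$ be odd. A very general polarized variety of $K3^{[n]}$ type of divisibility 1, of any degree, has $Z^4(X)\neq0$ and $H^3_{\rm nr}(X,\mathbb Z/2)\ne0$.*

For moduli spaces of sheaves, we show that there is no other obstruction. Let $S$ be a projective K3 surface with transcendental lattice $T(S)$. Let $M$ be the moduli space of stable sheaves on $S$ with primitive Mukai vector $v$, for a $v$-generic polarization. Let $d$ be the greatest common divisor of the Mukai pairings of $v$ with all algebraic Mukai vectors.

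**Theorem 1.4** (Theorem 4.3). *Assume that $\operatorname{End}_{\rm Hdg}(T(S)_{\mathbb Q})=\mathbb Q$ and that $\dim M\ge6$. Then $Z^4(M)\simeq\mathbb Z/2$ if $\dim M\geq 10$ and $4\mid d$. In all other cases, $Z^4(M)=0$.*

For example, let $(S,H)$ be a very general polarized K3 surface of genus $g\ge3$. The compactified relative Picard variety of degree $k$ of the curves in $|H|$ has $v=(0,H,k+1-g)$ and $d=\gcd(2g-2,k+1-g)$. It therefore violates the integral Hodge conjecture in codimension 2 exactly when $g\ge5$ is odd and $k\equiv g-1\pmod 4$.

For very general $(X,h)$ with $n\geq4$ and $(2n-2)/\operatorname{div}(h)$ not divisible by 4, we do not know whether $\eta_X$ is algebraic.

The obstruction that we use is that $\operatorname{Sq}^2$ of an algebraic class is the reduction of an integral *Hodge* class. Benoist [Be] used it to construct nonalgebraic classes. It rests on the fact that Chern classes of subvarieties push forward to Hodge classes, which Benoist and Debarre also exploit in [BD, Proposition 3.3]. For related Hodge-theoretic obstructions in the period-index problem, see [Ho].

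To apply it, we need the integral Hodge classes of degree 6. We avoid listing them by working in a polynomial ring $A$ of universal Chern classes, whose Hodge classes are easy to find (Section 2). By results of Markman, $H^*(X,\mathbb Z)$ is a quotient of the kernel of a derivation $D$ of $A$, and the obstruction becomes a condition on the image of $D$ (Section 3). In Section 4, we construct the cycles needed for Theorem 1.4. The essential one comes from the exterior square of the twisted universal sheaf.

**Conventions.** Varieties are complex. A class is *algebraic* if it is a $\mathbb Z$-linear combination of classes of subvarieties. We write $\operatorname{Hdg}(V)$ for the group of integral Hodge classes of an integral Hodge structure $V$ of even weight, and $K(X)$ for topological $K$-theory.

## 2. A ring of universal Chern classes

### 2.1. Three derivations

Let $\Lambda$ be an even unimodular lattice, with a basis $(x_i)$ and dual basis $(x_i^*)$. Fix a primitive vector $v\in\Lambda$ with $m:=(v,v)>0$, and set $r(x):=(v,x)$.

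Let $A=\bigoplus A^k$ be the commutative graded ring generated by symbols $c_k(x)$ of degree $k\ge1$, for $x\in\Lambda$, subject to the Whitney relations $c(x+y)=c(x)c(y)$, where $c=1+c_1+c_2+\cdots$. It is the polynomial ring over $\mathbb Z$ in the $c_k(x_i)$. One should think of $c(x)$ as the total Chern class of a virtual bundle of rank $r(x)$.

The Newton power sums $p_k(x)\in A^k$ are additive in $x$, and $A_{\mathbb Q}$ is the polynomial ring in the $p_k(x_i)$ for $k\geq1$. We set $p_0(x):=r(x)$. We identify $x$ with $c_1(x)=p_1(x)$, so that $\operatorname{Sym}\Lambda\subset A$ and $p_2(x)=x^2-2c_2(x)$. Products such as $x^2$ are always taken in $A$.

Define derivations $D$, $L$, and $\partial_t$ (for $t\in\Lambda$) of $A_{\mathbb Q}$ by
$$Dp_k(x)=k\,p_{k-1}(x),\qquad Lp_k(x)=k\,p_{k+1}(x),\qquad \partial_tp_k(x)=\begin{cases}(t,x)&\text{if }k=1,\\0&\text{if }k\ge2.\end{cases}$$
Checking on generators gives
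$$DL-LD=2k\quad\text{on }A^k_{\mathbb Q}.\tag{2.1}$$
On Chern classes, one has
$$\exp(sD)\,c_k(x)=\sum_{j=0}^k\binom{r(x)-j}{k-j}s^{k-j}c_j(x),\tag{2.2}$$
$$Lc_k(x)=c_1(x)c_k(x)-(k+1)c_{k+1}(x),\qquad \partial_tc_k(x)=(t,x)\,c_{k-1}(x).\tag{2.3}$$
Indeed, in terms of Chern roots $z_j$, the derivations $D$ and $L$ are $\sum\partial/\partial z_j$ and $\sum z_j^2\,\partial/\partial z_j$. This proves the first two formulas for large rank, hence for all ranks by polynomiality. The third follows from $c=\exp(p_1-p_2/2+\cdots)$. In particular, $D^j/j!$, $L$, and $\partial_t$ preserve $A$.

Formula (2.2) describes the tensor product by a line bundle with first Chern class $s$. The subring
$$R:=\ker(D\colon A\to A)$$
thus consists of the classes that are insensitive to such a twist. With rational coefficients, this is the ring of weight zero descendents studied in [BLM].

**Lemma 2.1.** *Let $u\in\Lambda$ be such that $r(u)=1$. Then*
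$$\Pi_u(g):=\sum_{j\ge0}(-u)^j\,\frac{D^jg}{j!}$$
*defines a ring retraction $A\to R$ with kernel $uA$.*

*Proof.* The map $\Pi_u$ is the ring morphism $\exp(sD)\colon A\to A[s]$ followed by $s\mapsto-u$. As $Du=1$, the sum $D\Pi_u(g)$ telescopes to zero. Finally, $\Pi_u$ is the identity on $R$, kills $u$, and is congruent to the identity modulo $u$. $\square$

The same argument applies over $\mathbb Q$ to $u=v/m$. It shows that $R_{\mathbb Q}$ is generated by the elements $\theta_k(x):=\Pi_{v/m}(p_k(x))$.

As $\Lambda$ is even, the element
$$w:=\tfrac12\sum_ix_ix_i^*=\tfrac12\sum_{i,j}(x_i^*,x_j^*)\,x_ix_j$$
belongs to $A^2$. One has $Lw=\sum_ip_2(x_i)x_i^*$, and
$$Dw=v,\qquad DLw=4w+p_2(v),\qquad\partial_tw=t,\qquad\partial_tLw=p_2(t).\tag{2.4}$$

### 2.2. Hodge classes in low degree

Suppose now that $\Lambda$ carries a Hodge structure of weight 2, compatible with its form, for which $v$ is a Hodge class. Set $N:=\operatorname{Hdg}(\Lambda)$ and $T:=N^\perp$, and define $d>0$ by
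$$r(N)=d\,\mathbb Z.$$
The integer $d$ divides $m$. We give $A^k$ the Hodge structure of weight $2k$ for which the products and the maps $p_j$ are morphisms, up to Tate twists. The derivations $D$ and $L$ are then morphisms too, and $R^k$ is a Hodge substructure.

Let $B\subset A$ be the subring generated by the $c_k(x)$ with $x\in N$. It consists of Hodge classes. Since $N$ is a direct summand of the group $\Lambda$, one has $B=A\cap B_{\mathbb Q}$.

In the rest of this section, we assume:

$(*)$ *The lattice $T$ is nondegenerate of rank at least 3, and the Hodge group of $\Lambda$ is $\operatorname{SO}(T_{\mathbb Q})$.*

**Lemma 2.2.** *One has*

(a) $\operatorname{Hdg}(A^2)=\mathbb Zw\oplus B^2$;

(b) $\operatorname{Hdg}(A^3)=\mathbb Z\,Lw\oplus wN\oplus B^3$.

*Proof.* The ring $A_{\mathbb Q}$ is the tensor product of $B_{\mathbb Q}$ and of the algebra generated by the $p_k(t)$ for $t\in T$. In degrees 1, 2, and 3, the latter is
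$$T_{\mathbb Q},\qquad \operatorname{Sym}^2T_{\mathbb Q}\oplus T_{\mathbb Q},\qquad \operatorname{Sym}^3T_{\mathbb Q}\oplus T_{\mathbb Q}^{\otimes2}\oplus T_{\mathbb Q}.$$
The invariants of $\operatorname{SO}(T_{\mathbb Q})$ in these spaces have dimensions 0, 1, and 1. The nonzero ones are spanned by $w_T$ and $Lw_T$, where $w=w_N+w_T$ is the decomposition induced by $\Lambda_{\mathbb Q}=N_{\mathbb Q}\oplus T_{\mathbb Q}$. This proves both assertions with rational coefficients. For the integral statements, we use the $\partial_t$ with $t\in T$, which preserve $A$ and kill $B$.

Suppose that $g=aw+b$ lies in $A$, with $a\in\mathbb Q$ and $b\in B_{\mathbb Q}$. Then $\partial_tg=at$ lies in $\Lambda$ for all $t\in T$. Hence $a\in\mathbb Z$, and so $b\in B$. This proves (a).

Suppose that $G=\lambda Lw+wy+b$ lies in $A$, with $\lambda\in\mathbb Q$, $y\in N_{\mathbb Q}$, and $b\in B_{\mathbb Q}$. For a primitive $t\in T$, formula (2.4) shows that
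$$\partial_tG=\lambda p_2(t)+ty=-2\lambda\,c_2(t)+t\,(\lambda t+y)$$
lies in $A$. Complete $t$ to a basis of $\Lambda$, and read the coefficients in the corresponding polynomial generators of $A$. We obtain $\lambda t+y\in\Lambda$.

Apply this to two distinct vectors $t_1,t_2$ of a basis of $T$. Then $\lambda(t_1-t_2)\in\Lambda$, so $\lambda\in\mathbb Z$. It follows that $y\in N$, and then that $b\in B$. $\square$

For $g\in\operatorname{Hdg}(A^2)$, let $a(g)\in\mathbb Z$ be the coefficient of $w$ in Lemma 2.2(a).

**Proposition 2.3.** *Assume that $4\mid d$. Let $g\in\operatorname{Hdg}(R^2)$. If $Lg$ is congruent modulo $2A$ to an element of $\operatorname{Hdg}(R^3)$, then $a(g)$ is even.*

*Proof.* Write $Lg=H+2G$ with $H\in\operatorname{Hdg}(R^3)$ and $G\in A^3$. Then $G$ is a Hodge class. Since $Dg=DH=0$, formula (2.1) gives $DG=2g$.

By Lemma 2.2(b), we can write $G=\lambda Lw+wy+b$ with $\lambda\in\mathbb Z$, $y\in N$, and $b\in B$. By (2.4),
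$$DG\equiv(4\lambda+r(y))\,w\pmod{B^2}.$$
Hence $2a(g)=4\lambda+r(y)$, which is divisible by 4. $\square$

## 3. A nonalgebraic class

### 3.1. The cohomology of varieties of $K3^{[n]}$ type

Let $S$ be a projective K3 surface. Its Mukai lattice is $\Lambda=K(S)$, with the pairing $(x,y)=-\chi(x^\vee\otimes y)$. It is even and unimodular of rank 24. Let $M$ be a moduli space as in the introduction. It is of $K3^{[n]}$ type, with $m=(v,v)=2n-2$.

The twisted universal sheaf defines a class $\mathcal E\in K(S\times M)$, unique up to tensor product by a topological line bundle on $M$. Let $\pi$ be the projection along $S$, and set
$$e_x:=-\pi_!(x^\vee\otimes\mathcal E)\in K(M).$$
This class has rank $r(x)$, and the Künneth decomposition of $\mathcal E$ is $\sum_ix_i^*\boxtimes e_{x_i}$. Consequently, the relative $\operatorname{Ext}$ complex on $M\times M$ has class $-\mathcal W$, where
$$\mathcal W=\sum_ie_{x_i}^\vee\boxtimes e_{x_i^*}.\tag{3.1}$$
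The restriction of $\mathcal W$ to the diagonal is $[T_M]-2$.

For a class $\mathcal F$ of nonzero rank, set $\kappa(\mathcal F)=\operatorname{ch}(\mathcal F)\exp(-c_1(\mathcal F)/\operatorname{rk}\mathcal F)$. We use the following results.

1. The map $x\mapsto c_1(e_x)$ is a Hodge isometry $v^\perp\to H^2(M,\mathbb Z)$ (Mukai, O'Grady, Yoshioka; see [M3, Section 3.1]).
2. The ring $H^*(M,\mathbb Z)$ is torsion-free and generated by the Chern classes of the $e_x$ ([M1, Theorem 1]; see also [M2]).
3. For $M=S^{[n]}$, the components of $\kappa(\mathcal W)$ of cohomological degree less than $4n$ remain Hodge classes on $X\times X$, for every hyperkähler deformation $X$ of $M$ [M3, Proposition 1.2 and Lemma 3.2].
4. For every $X$ of $K3^{[n]}$ type, there is a coherent sheaf on $X\times X$ whose second Chern class restricts to $m(c_2(X)-q^\vee)$ on $\{\mathrm{pt}\}\times X$ [M3, Theorem 1.4, Lemmas 1.5 and 2.4].

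Let $X$ be a projective hyperkähler variety of $K3^{[n]}$ type, with $n\ge3$. If $X$ is given as a moduli space, we use the data $(\Lambda,v,e)$ above. In general, we transport these data from $S^{[n]}$ along a deformation. We then give $\Lambda_{\mathbb Q}=\mathbb Qv\oplus H^2(X,\mathbb Q)$ the Hodge structure that extends the one on $H^2(X,\mathbb Q)$ and for which $v$ is a Hodge class.

In both cases, $T$ is the transcendental lattice of $X$, and there is a ring morphism
$$\varphi\colon A\longrightarrow H^*(X,\mathbb Z),\qquad c_k(x)\longmapsto c_k(e_x).$$
By (2.2), its restriction to $R$ does not change when all the $e_x$ are tensored by the same line bundle. Fix $u\in\Lambda$ with $r(u)=1$. After such a twist, we may assume that $\varphi(u)=0$. Then $\varphi=\varphi\circ\Pi_u$.

If $\operatorname{End}_{\rm Hdg}(T_{\mathbb Q})=\mathbb Q$, then $(*)$ holds by Zarhin's theorem [Za]. The rank of $T$ is then at least 3, since rank 2 forces complex multiplication.

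**Proposition 3.1.**

(a) *For $k\le3$, the map $\varphi\colon R^k\to H^{2k}(X,\mathbb Z)$ is a surjective morphism of Hodge structures.*

(b) *It is bijective if $k=2$ and $n\ge4$.*

(c) *If $k=2$, or if $k=3$ and $n\ge5$, every element of $R^k$ whose image is a Hodge class is itself a Hodge class.*

*Proof.* Before any twist, $H^*(X,\mathbb Z)$ is generated by $\varphi(R)$ and $\varphi(u)$, by (2) and Lemma 2.1. By (1), the class $\varphi(u)$ belongs to $\varphi(R^1)$. So $\varphi|_R$ is surjective.

To prove that it is a morphism, it suffices to treat the maps $x\mapsto\varphi(\theta_k(x))$. These are given by
$$\sum_k\varphi(\theta_k(x))/k!=\operatorname{ch}(e_x)\exp(-c_1(e_v)/m).$$
If $X$ is a moduli space, the class $\operatorname{ch}(\mathcal E)\exp(-c_1(e_v)/m)$ is a sum of Hodge classes. Indeed, multiplying its component of degree $2k$ by $m^k$ gives the Chern character of the untwisted algebraic class $\psi^m(\mathcal E)\otimes\det(e_v)^{-1}$, where $\psi^m$ is the Adams operation. We conclude by the Riemann–Roch theorem.

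If $X$ is a deformation of $S^{[n]}$, formula (3.1) shows that the Künneth components of $k!\,\kappa(\mathcal W)$ in $H^0\otimes H^{2k}$ and $H^2\otimes H^{2k}$ are
$$1\otimes\varphi(\theta_k(v))\qquad\text{and}\qquad-\sum_i\varphi(\theta_1(x_i))\otimes\varphi(\theta_k(x_i^*)).$$
They are Hodge classes by (3). As $\theta_1$ is the orthogonal projection onto $v^\perp_{\mathbb Q}$, this says that $\varphi\circ\theta_k$ is a morphism on $\mathbb Qv$ and on $v^\perp_{\mathbb Q}$. This proves (a).

By Lemma 2.1, $R$ is a polynomial ring with 23 generators in degree 1 and 24 in each higher degree. Thus
$$\operatorname{rk}R^2=276+24=300,\qquad\operatorname{rk}R^3=2300+23\cdot24+24=2876.$$
Göttsche's formula [Gö] gives $b_4(X)=299$ for $n=3$ and $b_4(X)=300$ for $n\ge4$. It gives $b_6(X)=2875$ for $n=5$ and $b_6(X)=2876$ for $n\ge6$. This proves (b).

In the cases listed in (c), the kernel is a Hodge substructure of rank at most 1, hence of type $(k,k)$. If $\varphi(g)$ is a Hodge class, the components of $g$ of types other than $(k,k)$ lie in the complexified kernel, so they vanish. $\square$

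### 3.2. The class $\eta_X$

Set
$$f:=(m-1)\,w-c_2(v).$$
Since $Dw=v$ and $Dc_2(v)=(m-1)v$, one has $f\in\operatorname{Hdg}(R^2)$. The coefficient $m-1$ of $w$ is odd. The integrality statement in the next lemma makes explicit Markman's observation that $c_2(X)$ is divisible by 2 modulo $\operatorname{Sym}^2H^2(X,\mathbb Z)$ [M2, Section 1.3].

**Lemma 3.2.** *One has $c_2(X)=\varphi(2w-p_2(v))$ and $\eta_X=\varphi(f)$. In particular, $\eta_X$ is an integral Hodge class. The class $2\eta_X$ is algebraic.*

*Proof.* Restricting (3.1) to the diagonal gives $\operatorname{ch}_2(T_X)=\varphi(p_2(v)-2w)$. This proves the first formula, as $c_1(X)=0$. By (1), one has $q^\vee=\varphi(2w-v^2/m)$. Hence
$$\eta_X=\varphi\big(mw-\tfrac12v^2-w+\tfrac12p_2(v)\big)=\varphi(f).$$
Finally, $2\eta_X=m(q^\vee-c_2(X))+(m-1)c_2(X)$ is algebraic by (4), since $H^4(X,\mathbb Z)$ is torsion-free. $\square$

### 3.3. The obstruction

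The following lemma is classical; see [Be] for general statements.

**Lemma 3.3.** *Let $\xi\in H^4(X,\mathbb Z)$ be algebraic. Then $\operatorname{Sq}^2\xi$ is the reduction modulo 2 of an integral Hodge class.*

*Proof.* By linearity and resolution of singularities, we may assume that $\xi=\iota_*1$ for a morphism $\iota\colon Y\to X$ with $Y$ smooth and projective. Thom's formula expresses $\operatorname{Sq}^2\xi$ as the pushforward of $w_2$ of the stable normal bundle. This is the reduction of $\iota_*(\iota^*c_1(X)-c_1(Y))$. $\square$

**Proposition 3.4.** *Assume that $n\ge5$, that $\operatorname{End}_{\rm Hdg}(T_{\mathbb Q})=\mathbb Q$, and that $4\mid d$. If $g\in\operatorname{Hdg}(R^2)$ and $\varphi(g)$ is algebraic, then $a(g)$ is even. In particular, $\eta_X$ is not algebraic.*

*Proof.* The operation $\operatorname{Sq}^2$ is a derivation on reductions of integral classes, and Wu's formula reads $\operatorname{Sq}^2c_k=c_1c_k+(k-1)c_{k+1}$. Comparing with (2.3), we get $\operatorname{Sq}^2\circ\varphi\equiv\varphi\circ L$ modulo 2.

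By (2.1), one has $DLg=4g$, so $\Pi_u(Lg)=Lg-4ug$. Therefore $\operatorname{Sq}^2\varphi(g)$ is the reduction of the image of $Lg-4ug\in R^3$.

By Lemma 3.3 and the surjectivity in Proposition 3.1(a), there is an element $\rho\in R^3$ such that
$$H:=Lg-4ug-2\rho\in R^3$$
maps to a Hodge class. By Proposition 3.1(c), $H$ is a Hodge class. Since $Lg\equiv H$ modulo $2A$, Proposition 2.3 shows that $a(g)$ is even. The last assertion follows because $a(f)$ is odd. $\square$

**Theorem 3.5.** *Let $(X,h)$ be a very general primitively polarized hyperkähler variety of $K3^{[n]}$ type, with $n\ge5$ and $(2n-2)/\operatorname{div}(h)$ divisible by 4. Then $\eta_X$ has order 2 in $Z^4(X)$.*

*Proof.* As $(X,h)$ is very general, its Néron–Severi group is $\mathbb Zh$ and $\operatorname{End}_{\rm Hdg}(T_{\mathbb Q})=\mathbb Q$. By Lemma 3.2 and Proposition 3.4, it suffices to check that $d=m/\operatorname{div}(h)$.

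Since $\Lambda$ is unimodular, orthogonal projection identifies $\Lambda/\mathbb Zv$ with the dual lattice of $v^\perp=H^2(X,\mathbb Z)$. It identifies $N/\mathbb Zv$ with $\mathbb Z\,h/\operatorname{div}(h)$. So $\mathbb Zv\oplus\mathbb Zh$ has index $\operatorname{div}(h)$ in $N$. The kernel of $r|_N$ is $\mathbb Zh$, so this index is also that of $m\mathbb Z$ in $d\mathbb Z$. $\square$

Corollary 1.3 follows, using the theorem of Colliot-Thélène and Voisin recalled in the introduction.

## 4. Moduli spaces of sheaves

In this section, $M$ is a moduli space of dimension $2n\ge6$ on a K3 surface $S$ with $\operatorname{End}_{\rm Hdg}(T(S)_{\mathbb Q})=\mathbb Q$. Then $N$ is the group of algebraic classes in $K(S)$, and $d$ is the integer of Theorem 1.4.

### 4.1. Twisted classes

Let $\alpha$ be a cocycle on $M$ by which the universal sheaf is twisted. As $H^3(M,\mathbb Z)=0$, there is an $\alpha$-twisted topological line bundle. Untwisting by its powers maps the Grothendieck group of $\alpha^j$-twisted coherent sheaves to topological $K$-theory, both on $M$ and on $S\times M$. We say that the classes in the image have *weight* $j$.

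The class $\mathcal E$ has weight 1 by construction. Weights add under tensor products, change sign under duality, and are preserved by $\pi_!$. The operations $\lambda^k$ and $\psi^k$ multiply them by $k$. Thus, for $x\in N$, the class $e_x$ has weight 1 and its determinant has weight $r(x)$. A class of weight 0 has algebraic Chern classes.

These rules have a formal counterpart in $A_{\mathbb Q}$. The series $\operatorname{ch}(x):=\sum p_k(x)/k!$ satisfies $D\operatorname{ch}(x)=\operatorname{ch}(x)$. Hence the formal Chern character of an expression of weight $j$ in the $e_x$, formed with tensor products, duals, determinants, and Adams operations, is an eigenvector of $D$ with eigenvalue $j$. For $j=0$, the formal Chern classes lie in $R_{\mathbb Q}$.

Fix $x_0\in N$ with $r(x_0)=d$. Then $N=\mathbb Zx_0\oplus N_0$, where $N_0=N\cap v^\perp$ is identified by $\varphi$ with the Néron–Severi group of $M$.

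**Lemma 4.1.** *If $g\in\operatorname{Hdg}(R^2)$ and $a(g)$ is even, then $\varphi(g)$ is algebraic.*

*Proof.* The element $2w-p_2(v)$ of $\operatorname{Hdg}(R^2)$ maps to $c_2(M)$. Subtracting a multiple of it, we may assume that $g\in B^2$. We can then write
$$g=c_2(x)+Q,\qquad x\in N,\quad Q\in\operatorname{Sym}^2N.$$
The vector $x$ depends additively on $g$; we denote it by $\sigma(g)$.

Write $x=jx_0+y$ with $y\in N_0$. The equation $Dg=0$ gives
$$(jd-1)(jx_0+y)=-DQ\in2d\,\mathbb Zx_0\oplus dN_0.$$
So $y\in dN_0$ and $d\mid j$. If $d$ is even, then moreover $2d\mid j$.

The second Chern classes of the weight 0 classes
$$e_{y'}\otimes e_{x_0}^\vee\quad(y'\in N_0),\qquad e_{x_0}\otimes e_{x_0}^\vee,\qquad\psi^d(e_{x_0})\otimes\det(e_{x_0})^{-1}$$
are algebraic. They come from elements of $B^2\cap R$ on which $\sigma$ takes the values $dy'$, $2dx_0$, and $d^2x_0$, as one sees by computing $\operatorname{ch}_2$ modulo $\operatorname{Sym}^2N_{\mathbb Q}$. Since $\gcd(2d,d^2)=d$ for odd $d$, these values generate a group that contains $\sigma(g)$.

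We may therefore assume that $g\in\operatorname{Sym}^2N$. Then $Dg=0$ forces $g\in\operatorname{Sym}^2N_0$, and $\varphi(g)$ is a combination of products of divisor classes. $\square$

### 4.2. The exterior square of the universal sheaf

**Lemma 4.2.** *If $n\ge4$ and $4\nmid d$, there is an element $g\in\operatorname{Hdg}(R^2)$ such that $a(g)$ is odd and $\varphi(g)$ is algebraic.*

*Proof.* The class $\mathcal F:=-\pi_!(\lambda^2\mathcal E)$ has weight 2. From $2\lambda^2\mathcal E=\mathcal E\otimes\mathcal E-\psi^2\mathcal E$ and the Künneth decomposition of $\mathcal E$, we obtain
$$2\mathcal F=\sum_ie_{x_i}\otimes e_{(x_i^*)^\vee}-\psi^2(e_z),\tag{4.1}$$
where $z\in\Lambda$ is defined by $(z,x)=-\chi(\psi^2x)$ for all $x\in\Lambda$.

The Chern character of a class $t\in T$ is concentrated in $H^2(S,\mathbb Z)$. Hence $\chi(\psi^2t)=0$ and $t^\vee=-t$. It follows that $z\in N$, and that
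$$\sum_ix_i\,(x_i^*)^\vee\equiv-2w\pmod{B^2_{\mathbb Q}}.$$
In degrees at most 2, the other terms of the formal Chern character of (4.1) involve only $v^\vee$ and $z$, which lie in $N$. The formal Chern character of $\mathcal F$ therefore satisfies
$$\operatorname{ch}_1\in B^1_{\mathbb Q},\qquad\operatorname{ch}_2\equiv-w\pmod{B^2_{\mathbb Q}}.$$

Let $k$ be the odd part of $d$. By hypothesis, $d$ divides $2k$, so
$$\psi^k(\mathcal F)\otimes\det(e_{x_0})^{-2k/d}$$
is defined and has weight 0. Its second Chern class is algebraic. It equals $\varphi(g)$ for some $g\in R^2_{\mathbb Q}$ with $g\equiv k^2w$ modulo $B^2_{\mathbb Q}$. By Proposition 3.1(b), $g$ is integral. It is a Hodge class, and $a(g)=k^2$ is odd. $\square$

**Theorem 4.3.** *The group $Z^4(M)$ is generated by $\eta_M$. It has order 2 if $n\ge5$ and $4\mid d$, and it vanishes otherwise.*

*Proof.* By Proposition 3.1, the integral Hodge classes of degree 4 on $M$ are the images of the elements of $\operatorname{Hdg}(R^2)$. By Lemma 4.1, the group $Z^4(M)$ has order at most 2, and it is generated by $\varphi(g)$ for any $g$ with $a(g)$ odd. This applies to $g=f$.

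If $n=3$, the relation $4q^\vee=3c_2(M)$ [M3, footnote to Lemma 1.5] gives $\eta_M=c_2(M)$, so $Z^4(M)=0$. If $n\ge4$ and $4\nmid d$, then $Z^4(M)=0$ by Lemma 4.2. If $n\ge4$ and $4\mid d$, then $n\ge5$ because $d$ divides $2n-2$, and $\eta_M$ is not algebraic by Proposition 3.4. $\square$

**Remark 4.4.** Hilbert schemes have $d=1$, so $\eta$ is algebraic on $S^{[n]}$ for $S$ as above. For odd $n\ge5$, this class stays Hodge under all deformations, but it does not stay algebraic under all projective deformations. Its nonalgebraicity in Theorem 3.5 therefore cannot be detected by topology alone.
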